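\documentclass{article}

\usepackage[a4paper, margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{times,microtype,amsmath,amsthm,amssymb}
\usepackage[authoryear,round]{natbib}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}

\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\title{\textbf{Sharp Rates for Global Optimisation of\\ Mat\'ern Gaussian Processes}}
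\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Bayesian optimisation searches for the maximum of a function by treating it as a sample from a Gaussian process.
We determine how fast such a search can converge when the model is correct.
For a Mat\'ern process of any smoothness $\nu>0$ on $[0,1]^d$, the least expected error attainable with $n$ adaptively chosen exact evaluations is $\exp(-\Theta(n^{2\nu/(2\nu+d)}))$, and the upper confidence bound method attains this rate.
When $\nu<2$, adaptive stopping does not improve the order of the cost.
In particular, the known bound of $\log^2(1/\varepsilon)$ evaluations for Brownian motion is optimal.
For noisy evaluations we show that the upper confidence bound method has expected cumulative regret at most $\sqrt{n}$ times a power of $\log n$, whatever $\nu$ and $d$ are.
The proofs use the factorisation of a kernel determinant into conditional variances, rescaled bump functions, and a new exponential tail bound for the size of the set on which a sample path is nearly maximal.
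\end{abstract}

\section{Introduction}

Bayesian optimisation, which goes back to \citet{Kushner1964}, is a standard way to maximise a function that is expensive to evaluate.
The function is modelled as a Gaussian process $Z$ on $\Omega=[0,1]^d$ and each evaluation point is selected using the values seen so far.
The usual covariance is a Mat\'ern kernel, that is, a stationary kernel with spectral density proportional to $(\varrho^2+\norm{\xi}^2)^{-\nu-d/2}$, where $\varrho>0$ is an inverse length scale and $\nu>0$ is the smoothness.
Let $\mu_t$ and $\sigma_t$ be the conditional mean and standard deviation of $Z$ after $t$ evaluations.
The upper confidence bound method, or GP-UCB \citep{Srinivas2010}, evaluates $Z$ at
\begin{equation} \label{eq:ucb}
  x_t \in \argmax_{x\in\Omega} \big\{ \mu_{t-1}(x)+\beta_t\sigma_{t-1}(x) \big\},
\end{equation}
where $(\beta_t)$ is a given positive sequence.
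The quality of a point $x$ is measured by its \emph{gap} $\Delta(x)=\max_\Omega Z-Z(x)$.
This article is about the quantity
\begin{equation*}
  e_n=\inf \E[\Delta(\hat x)],
\end{equation*}
where the infimum is over all methods that recommend a point $\hat x$ after $n$ exact evaluations.
It is the error of the Bayes optimal method, which practical methods try to imitate.

To our knowledge, the order of $\log e_n$ has not been identified for any Mat\'ern process, nor for Brownian motion, which corresponds to $d=1$ and $\nu=1/2$.
The closest results are the following.
\begin{itemize}
\item For \emph{Brownian motion}, non-adaptive methods have error of order $n^{-1/2}$ at best \citep{Ritter1990}, whereas adaptive methods reach every polynomial order \citep{Calvin2017}.
\citet{Grill2018} find a point with gap at most $\varepsilon$, with probability $1-\varepsilon$, using $O(\log^2(1/\varepsilon))$ evaluations on average.
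They leave open whether this is optimal.
The lower bound of \citet{Calvin2007} is of order $\log(1/\varepsilon)\log\log(1/\varepsilon)$.
\item For \emph{more general Gaussian processes}, \citet{Grunewalder2010} bound the expected error by a power of $n$.
\citet{deFreitas2012} obtain almost exponential convergence for smooth processes with a non-degenerate maximum.
Their bound holds with a fixed probability and has path-dependent constants, so it gives no rate for $e_n$.
\item In the \emph{worst case} over the unit ball of the reproducing kernel Hilbert space, the optimal rate is $n^{-\nu/d}$ and a grid attains it \citep{Bull2011}.
\end{itemize}
We settle the average-case problem for every smoothness and dimension.

\begin{namedtheorem}[Optimal rate --- Theorem~\ref{thm:main}]
Let $\nu>0$ and $d\geq1$.
There are positive constants $c$ and $C$ such that
\begin{equation*}
  \exp\big(\!-Cn^{2\nu/(2\nu+d)}\big) \leq e_n \leq \exp\big(\!-cn^{2\nu/(2\nu+d)}\big)
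\end{equation*}
for all large $n$.
The upper bound is attained by GP-UCB with $\beta_t=t^{\nu/(2\nu+d)}$.
\end{namedtheorem}

Accuracy $\varepsilon$ thus costs of the order of $\log^{1+d/(2\nu)}(1/\varepsilon)$ evaluations.
Our proof of the lower bound uses rare and unusually flat paths, so one may hope that a method which decides for itself when to stop is cheaper on average.
For $\nu<2$ it is not.

\begin{namedtheorem}[Adaptive stopping does not help --- Theorem~\ref{thm:stopping}]
Let $\nu<2$ and let $\varepsilon$ be small.
If a method satisfies $\PP(\Delta(\hat x)>\varepsilon)\leq\varepsilon$, then its expected number of evaluations is at least $c\log^{1+d/(2\nu)}(1/\varepsilon)$.
\end{namedtheorem}

It follows that the method of \citet{Grill2018} has optimal cost (Corollary~\ref{cor:bm}).

The same tools apply to evaluations corrupted by Gaussian noise, where the customary criterion is the cumulative regret $R_n=\sum_{t=1}^n\Delta(x_t)$.
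Up to logarithms, the analysis of GP-UCB by maximal information gain yields the bound $n^{(\nu+d)/(2\nu+d)}$ \citep{Srinivas2010, Vakili2021}.
The order $\sqrt n$, again up to logarithms, is known to be optimal when $d=1$ and $\nu>2$ \citep{Scarlett2018} and for Brownian motion \citep{Wang2022}.
\citet{Iwazaki2025} proved that GP-UCB attains this order with high probability if the kernel is sufficiently smooth.
That proof uses the quadratic shape of the path near its maximum and requires at least $\nu>2$.
We need no restriction on $\nu$.

\begin{namedtheorem}[Square root regret under noise --- Theorem~\ref{thm:noisy}]
Let $\nu>0$ and $d\geq1$.
If $\beta_t=b\sqrt{\log(t+1)}$ with $b$ large enough, then GP-UCB satisfies $\E[R_n]=O(\sqrt n\,(\log n)^{1+d/(4\nu)})$.
\end{namedtheorem}

Our approach comes from a different problem.
To study estimates of $\nu$, \citet[Lemma~2.1 and Propositions~3.6 and~3.7]{Karvonen2023} writes the log-determinant of a kernel matrix as a sum of logarithms of conditional variances.
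He bounds these variances from above by approximation theory and from below by rescaled bump functions.
We use both halves of this idea.
Expanding one determinant in two different orders bounds the number of steps that GP-UCB takes in terms of the size of the nearly maximal sets of $Z$.
Bump functions then show that these sets are small.

The second step is the main difficulty.
Suppose that $z_1,\ldots,z_\ell$ are fixed and that $z_i$ is at distance $\rho_i$ from its predecessors.
The bump function bound on the determinant shows that the density of $(Z(z_1),\ldots,Z(z_\ell))$ is at most $\prod_i C\rho_i^{-\nu}$.
It is therefore exponentially unlikely that every $Z(z_i)$ lies within a small multiple of $\rho_i^\nu$ of a given level.
But near-maximisers are not fixed, and a union bound over their positions costs too much.
Instead, we use the bumps to lower the path at these points and show that their positions can be read off from the lowered path.
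This is a Peierls-type counting argument in the spirit of the isolation lemma of \citet{Mulmuley1987} and its descendants in smoothed analysis \citep{Brunsch2015}.
Measuring the cost of optimisation by nearly maximal sets is standard \citep{Munos2011, Shekhar2018}, and \citet{Grill2018} bounded their expected size for Brownian motion.

Section~\ref{sec:general} contains four facts that hold for any kernel.
The main results are proved in Section~\ref{sec:matern}, and their limitations are discussed in Section~\ref{sec:discussion}.

\section{General Results} \label{sec:general}

Throughout, $Z$ is a zero-mean Gaussian process on $\Omega$ with continuous paths and covariance kernel $K$.
The reproducing kernel Hilbert space of $K$ is $H(K)$ and its norm is $\norm{\cdot}_K$.

\subsection{Sequential Methods}

A \emph{method} observes $y_t=Z(x_t)+\tau\zeta_t$ for $t=1,2,\ldots$, where $\tau\geq0$ and the $\zeta_t$ are standard normal and independent of each other and of $Z$.
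The evaluations are \emph{exact} if $\tau=0$.
The point $x_t$, the decision to stop, and the recommendation $\hat x\in\Omega$ are measurable functions of the earlier observations and of an independent random seed.
Given the first $t$ observations, $Z$ is Gaussian, and its mean $\mu_t$ and variance $\sigma_t^2$ are the same as if $x_1,\ldots,x_t$ had been fixed in advance.
The following argument is due to \citet{Srinivas2010}.

\begin{lemma} \label{lem:ucb}
Let $G\subset\Omega$ and $I\subset\mathbb N$ be finite and let the points be given by~\eqref{eq:ucb}.
With probability at least $1-(|G|+1)\sum_{t\in I}e^{-\beta_t^2/2}$ we have
\begin{equation*}
  \max_G Z-Z(x_t)\leq 2\beta_t\sigma_{t-1}(x_t) \quad\text{for every } t\in I.
\end{equation*}
\end{lemma}
\begin{proof}
Conditionally on the past, each of the inequalities $Z(x)\leq\mu_{t-1}(x)+\beta_t\sigma_{t-1}(x)$, for $x\in G$, and $Z(x_t)\geq\mu_{t-1}(x_t)-\beta_t\sigma_{t-1}(x_t)$ fails with probability at most $e^{-\beta_t^2/2}$.
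When they all hold, the claim follows from~\eqref{eq:ucb}.
\end{proof}

\subsection{Determinants}

Fix points $z_1,\ldots,z_n\in\Omega$, not necessarily distinct, and positive numbers $v_1,\ldots,v_n$.
Let $Y_i$ be $Z(z_i)$ plus independent $N(0,v_i)$ noise and define
\begin{equation} \label{eq:info}
  \mathcal I=\sum_{i=1}^n\log\Big(1+\frac{V_i}{v_i}\Big), \quad\text{where}\quad V_i=\Var[Z(z_i)\mid Y_1,\ldots,Y_{i-1}].
\end{equation}

\begin{lemma} \label{lem:order}
The value of $\mathcal I$ does not depend on the order of the pairs $(z_i,v_i)$, and it does not decrease when further pairs are added.
\end{lemma}
\begin{proof}
The determinant of the covariance matrix $\Sigma$ of $(Y_1,\ldots,Y_n)$ is the product of the successive conditional variances $V_i+v_i$.
Thus $\mathcal I=\log\det\Sigma-\sum_i\log v_i$, which is invariant under permutations.
A pair appended to the end of the list contributes a non-negative term.
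\end{proof}

\subsection{Perturbations of the Path}

\begin{lemma} \label{lem:shift}
If $E\subset C(\Omega)$ is measurable, $h\in H(K)$, and $\theta\in(0,1)$, then
\begin{equation*}
  \PP(Z\in E)\leq \exp\Big(\frac{\norm{h}_K^2}{2\theta}\Big)\,\PP(Z+h\in E)^{1-\theta}.
\end{equation*}
The same holds if $E$ depends on a random seed that is independent of $Z$.
\end{lemma}
\begin{proof}
By the Cameron--Martin theorem, the law of $Z-h$ has density $\exp(-U-\norm{h}_K^2/2)$ with respect to that of $Z$, where $U=U(Z)\sim N(0,\norm{h}_K^2)$.
Hence $\PP(Z\in E)$ is the expectation of this density over the event $\{Z+h\in E\}$.
The $L^{1/\theta}$-norm of the density is $\exp((1/\theta-1)\norm{h}_K^2/2)$, so H\"older's inequality gives the claim.
\end{proof}

Both of our lower bounds rest on the following consequence.

\begin{proposition} \label{prop:hidden}
Consider a method that uses exact evaluations.
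Let $\varepsilon>0$ and let $\mathcal B\subset H(K)$ be a finite set with $\norm{h}_K^2\leq u$ for all $h\in\mathcal B$.
Let $F$ be the event that the method stops and some $h\in\mathcal B$ vanishes at $\hat x$ and at every evaluation point and satisfies $\max_\Omega(Z+h)>Z(\hat x)+\varepsilon$.
Then
\begin{equation*}
  \PP(F)\leq|\mathcal B|\,e^{u}\,\PP(\Delta(\hat x)>\varepsilon)^{1/2}.
\end{equation*}
\end{proposition}
\begin{proof}
Given the seed, let $F_h$ be the set of paths for which $F$ occurs with a particular $h$.
If $f\in F_h$, the method sees the same data on $f$ and on $f+h$, and so it recommends a point whose gap for $f+h$ exceeds $\varepsilon$.
Therefore $\PP(Z-h\in F_h)\leq\PP(\Delta(\hat x)>\varepsilon)$.
Apply Lemma~\ref{lem:shift} to $-h$ with $\theta=1/2$ and sum over $\mathcal B$.
\end{proof}

\section{Optimisation of Mat\'ern Processes} \label{sec:matern}

From now on $|x|$ is the maximum norm of $x\in\R^d$, $B(x,r)$ is the closed ball in this norm, and $r_k=2^{-k}$.
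Dyadic cubes are closed and contained in $\Omega$.
The positive constants $c$ and $C$ may change from line to line.
Unless we say otherwise, they and the constants implied by $\lesssim$ and $\asymp$ depend only on $K$, $\nu$, and $d$.

\subsection{Sobolev Spaces and Bump Functions}

Let $H^s(\R^d)$ be the Sobolev space with squared norm $\int(1+\norm{\xi}^2)^s|\widehat f(\xi)|^2\,\mathrm d\xi$, and let $H^s(\Omega)$ be the space of restrictions to $\Omega$ with the quotient norm.
We use only the following property of the kernel.

\begin{assumption} \label{ass}
For some $\nu>0$, the space $H(K)$ equals $H^{\nu+d/2}(\Omega)$ and their norms are equivalent.
\end{assumption}

Mat\'ern kernels of smoothness $\nu$ satisfy this assumption \citep[e.g.,][Section~3.1]{Karvonen2023}, which is in force for the rest of the article.
The variance of a linear functional of $Z$ is its squared dual norm on $H(K)$, and so
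\begin{equation} \label{eq:var}
  \Var\Big[\sum_j a_jZ(z_j)\Big]\asymp\int_{\R^d}\Big|\sum_j a_je^{\mathrm i\xi\cdot z_j}\Big|^2(1+\norm{\xi}^2)^{-\nu-d/2}\,\mathrm d\xi .
\end{equation}

We record two consequences.
First, $\Var[Z(x)-Z(y)]\lesssim|x-y|^{\min\{\nu,1\}}$, so by Kolmogorov's continuity theorem some H\"older norm of $Z$ has finite second moment.
For each $\varepsilon\in(0,1)$ there is thus a grid $G\subset\Omega$ such that
\begin{equation} \label{eq:grid}
  |G|\leq C\varepsilon^{-C} \quad\text{and}\quad \PP\big(\max\nolimits_\Omega Z-\max\nolimits_G Z>\varepsilon\big)\leq\varepsilon .
\end{equation}
Second,
\begin{equation} \label{eq:smallball}
  \PP\big(\max\nolimits_\Omega|Z|<a\big)\geq\exp(-Ca^{-d/\nu}) \quad\text{for } a\in(0,1].
\end{equation}
For the Mat\'ern process this is Lemma~3 of \citet{Vaart2011}.
The general case follows from Anderson's inequality, because by~\eqref{eq:var} a multiple of the Mat\'ern kernel dominates $K$ in the positive-definite order.

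Fix a smooth function $\phi\colon\R^d\to[0,1]$ with $\phi(x)=1$ for $|x|\leq1/4$ and $\phi(x)=0$ for $|x|\geq3/8$.
For an integer $k\geq0$ and $z\in\Omega$, set
\begin{equation*}
  \phi_{k,z}(x)=r_k^\nu\,\phi\big((x-z)/r_k\big).
\end{equation*}

\begin{lemma} \label{lem:bumps}
Let $h=\sum_{i=1}^\ell w_i\phi_{k_i,z_i}$, where $|w_i|\leq1$ and bumps with equal $k_i$ have disjoint supports.
Then $\norm{h}_K^2\lesssim\ell$.
\end{lemma}
\begin{proof}
Put $s=\nu+d/2$ and let $h_k$ be the sum of the $\ell_k$ terms with $k_i=k$.
Scaling and disjointness of the supports give $\norm{h_k}_{H^a(\R^d)}^2\lesssim\ell_k2^{2k(a-s)}$ for each fixed integer $a\geq0$.
By H\"older's inequality in the Fourier domain the same holds for $a=2s$.
For $k\leq j$ we get
\begin{equation*}
  |\langle h_k,h_j\rangle_{H^s(\R^d)}|\leq\norm{h_k}_{H^{2s}(\R^d)}\norm{h_j}_{H^0(\R^d)}\lesssim2^{-s(j-k)}(\ell_k+\ell_j).
\end{equation*}
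Summation over $k$ and $j$ yields $\norm{h}_{H^s(\R^d)}^2\lesssim\ell$.
\end{proof}

\subsection{Nearly Maximal Sets}

Let $N_k$ be the least number of balls of radius $r_k$ that cover $\{x\in\Omega:\Delta(x)\leq r_k^\nu\}$, and let
\begin{equation*}
  M_L=\sum_{k=0}^LN_k .
\end{equation*}
Although $N_k$ can be of order $2^{kd}$, the next theorem shows that with overwhelming probability it is bounded on average over $k$.

\begin{theorem} \label{thm:near}
There is $C$ such that $\PP(M_L>C(L+u))\leq e^{-u}$ for every integer $L\geq1$ and every $u\geq0$.
\end{theorem}
\begin{proof}
Let $\eta\in(0,1)$ be a small constant to be chosen in Step~5.
No constant that appears before that choice depends on $\eta$.
For $f\in C(\Omega)$ write $f^*=\max_\Omega f$ and
\begin{equation*}
  S_k=\{x\in\Omega:f(x)\geq f^*-\eta r_k^\nu\}.
\end{equation*}
The \emph{first maximiser} of a continuous function on a compact set is its lexicographically smallest maximiser.
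A \emph{$k$-cell} is a dyadic cube of side $r_k/8$.

\medskip\noindent\emph{Step 1: Selection of points.}
We begin by selecting the first maximiser of $f$ on $\Omega$, which we call the root and assign level $0$.
Then, for $k=1,\ldots,L$, we go through the $k$-cells in a fixed order.
At the cell $Q$ we form the compact set
\begin{equation*}
  R_Q=\{x\in Q:|x-x'|\geq r_k\text{ for every point $x'$ selected so far}\}.
\end{equation*}
If $R_Q$ meets $S_k$, we \emph{mark} $Q$ and select the first maximiser $x_Q$ of $f$ on $R_Q$.
This point lies in $S_k$ and is assigned level $k$.

A selected point of level $k$ is \emph{alive} at level $j\in\{k,\ldots,L\}$ if its distance from $S_j$ is at most $r_j$.
Since $S_j$ and $r_j$ decrease with $j$, the point $x_Q$ is alive exactly at the levels $k,\ldots,k+\lambda_Q$ for some $\lambda_Q\geq0$, its \emph{lifetime}.
The root is always alive.
Let $a_j$ be the number of points alive at level $j$, let $\ell$ be the number of marked cells, and put $m=\sum_Q(\lambda_Q+1)$.
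Then
\begin{equation} \label{eq:alive}
  \sum_{j=0}^La_j=L+1+m .
\end{equation}
Moreover,
\begin{equation} \label{eq:cover}
  \text{$S_j$ is covered by the balls $B(x,r_j)$ with $x$ alive at level $j$.}
\end{equation}
This is clear for $j=0$.
If $j\geq1$ and $z\in S_j$ lies in the $j$-cell $Q$, then either $z\notin R_Q$ or $Q$ is marked.
In both cases a selected point of level at most $j$ lies within $r_j$ of $z$, and that point is alive at level $j$.

The \emph{pattern} of $f$ is the list $\gamma$ of its marked cells and their lifetimes.
The selected points themselves are not part of the pattern.
Let $E_\gamma$ be the Borel set of functions with pattern $\gamma$.
Fix $1\leq\ell\leq m$ and let $\Gamma$ be the set of patterns that occur with these values of $\ell$ and $m$.
We shall bound $\sum_{\gamma\in\Gamma}\PP(Z\in E_\gamma)$.

\medskip\noindent\emph{Step 2: A crude count of patterns.}
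At most $D=36^d$ of the $j$-cells lie within distance $r_{j-1}$ of a given $(j-1)$-cell.
Put $J=D(L+m)$, so that $D\sum_{j=1}^La_{j-1}\leq J$ by~\eqref{eq:alive}.
For each point alive at level $j$, choose a $j$-cell that contains it, taking its marked cell if it has level $j\geq1$.
By~\eqref{eq:cover} and $S_j\subset S_{j-1}$, every chosen $j$-cell is within $r_{j-1}$ of a chosen $(j-1)$-cell.
Once the chosen $0$-cell is known, we can therefore list the marked cells level by level by declaring each of at most $J$ cells to be marked, merely chosen, or neither.
There are at most $2^m$ possibilities for the lifetimes.
Hence
\begin{equation} \label{eq:crude}
  |\Gamma|\leq8^d\,3^J\,2^m\leq e^{3J}.
\end{equation}

\medskip\noindent\emph{Step 3: Bumps.}
For a marked $k$-cell $Q$ with centre $z$, let $\phi_Q=\phi_{k,z}$.
We have $|x_Q-z|\leq r_k/16$, and $x_Q$ is at distance at least $r_k$ from all earlier points.
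Consequently:
\begin{itemize}
\item[(a)] $\phi_Q=r_k^\nu$ on $B(x_Q,r_k/8)$, and this ball contains $Q$;
\item[(b)] $\phi_Q=0$ on $B(x',r_k/2)$ for every point $x'$ selected before $x_Q$;
\item[(c)] the bumps of distinct marked $k$-cells have disjoint supports.
\end{itemize}
Let $C_\nu=8^\nu(1+(1-2^{-\nu})^{-1})$ and $\delta_Q=\min\{\eta,C_\nu2^{-\nu\lambda_Q}\}$.
Let $W_\gamma$ be the set of vectors $w=(w_Q)$, indexed by the marked cells, in which $w_Q\in[0,1]$ is an integer multiple of $2\delta_Q$.
Define
\begin{equation*}
  h_{\gamma,w}=\sum_Qw_Q\phi_Q .
\end{equation*}
There are at least $1/(2\delta_Q)$ choices for $w_Q$, and $\delta_Q\leq(\eta C_\nu)^{1/2}2^{-\nu\lambda_Q/2}$.
Together with (c) and Lemma~\ref{lem:bumps}, this gives a constant $C_1$ such that
\begin{equation} \label{eq:W}
  \frac1{|W_\gamma|}\leq(C_1\sqrt\eta)^\ell\,2^{-\nu m/2} \quad\text{and}\quad \norm{h_{\gamma,w}}_K^2\leq C_1\ell .
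\end{equation}

\medskip\noindent\emph{Step 4: Decoding.}
We claim that, for every $g\in C(\Omega)$,
\begin{equation} \label{eq:decode}
  \#\big\{(\gamma,w):\gamma\in\Gamma,\ w\in W_\gamma,\ g+h_{\gamma,w}\in E_\gamma\big\}\leq\binom J\ell^2 .
\end{equation}
Take such a pair and apply Step~1 to $f=g+h_{\gamma,w}$.
Call a $k$-cell a \emph{candidate} if it meets $B(x,r_{k-1})$ for some $x$ alive at level $k-1$.
There are at most $J$ candidates at the levels $1,\ldots,L$, and by~\eqref{eq:cover} every marked cell is one of them.
The \emph{code} of $(\gamma,w)$ has two parts.
The first is the binary word that records which candidates are marked, in the order in which they are visited, padded with zeros to length $J$.
The second is the list of lifetimes in the order of selection.
There are at most $\binom J\ell\binom{m-1}{\ell-1}\leq\binom J\ell^2$ codes, so it suffices to show that $g$ and the code determine $(\gamma,w)$.

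The function $h_{\gamma,w}$ is non-negative and, by (b), vanishes at the root.
Thus the root is the first maximiser of $g$, and $f^*=\max_\Omega g$.

Suppose now that we have recovered the cells $Q'$, points $x_{Q'}$, and amplitudes $w_{Q'}$ of an initial segment of the selection.
The points alive at any completed level are then known, because the lifetimes are in the code.
So are the candidates at the next level.
The binary word therefore identifies the next marked cell $Q$, say a $k$-cell, and the earlier points determine $R_Q$.
We also know the function
\begin{equation*}
  g_Q=g+\sum_{Q'\text{ before }Q}w_{Q'}\phi_{Q'}=f-w_Q\phi_Q-\psi, \quad\text{where}\quad \psi=\sum_{Q'\text{ after }Q}w_{Q'}\phi_{Q'} .
\end{equation*}
By (a), $\phi_Q$ is constant on $R_Q$.
By (b), the non-negative function $\psi$ vanishes at $x_Q$.
It follows that $x_Q$ is the first maximiser of $g_Q$ on $R_Q$, and so $x_Q$ is recovered.
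Since $x_Q\in S_k$,
\begin{equation} \label{eq:w1}
  0\leq r_k^{-\nu}\big(f^*-g_Q(x_Q)\big)-w_Q\leq\eta .
\end{equation}
If $\lambda_Q\geq3$, put $j=k+\lambda_Q$ and $B=B(x_Q,r_j)\cap\Omega$.
Then $B$ meets $S_j$, and $\phi_Q=r_k^\nu$ on $B$ by (a).
Later bumps of level less than $j$ vanish on $B$ by (b).
By (c), we thus have $0\leq\psi\leq r_j^\nu/(1-2^{-\nu})$ on $B$, and so
\begin{equation} \label{eq:w2}
  0\leq r_k^{-\nu}\big(f^*-\max\nolimits_Bg_Q\big)-w_Q\leq C_\nu2^{-\nu\lambda_Q}.
\end{equation}
If $\lambda_Q<3$, then $\delta_Q=\eta$.
In every case, either~\eqref{eq:w1} or~\eqref{eq:w2} confines $w_Q$ to a known interval of length $\delta_Q$.
Such an interval contains at most one multiple of $2\delta_Q$, so $w_Q$ is recovered too.
Induction proves~\eqref{eq:decode}.

\medskip\noindent\emph{Step 5: Summation.}
Let $\pi_\gamma$ be the average of $\PP(Z+h_{\gamma,w}\in E_\gamma)$ over $w\in W_\gamma$.
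Setting $g=Z$ in~\eqref{eq:decode}, taking expectations, and using~\eqref{eq:W}, we get
\begin{equation*}
  \sum_{\gamma\in\Gamma}\pi_\gamma\leq\binom J\ell^2(C_1\sqrt\eta)^\ell\,2^{-\nu m/2}.
\end{equation*}
Let $\theta\in(0,1/2]$.
Lemma~\ref{lem:shift}, applied to a $w$ whose probability is at most the average, gives $\PP(Z\in E_\gamma)\leq e^{C_1\ell/\theta}\pi_\gamma^{1-\theta}$.
Now use H\"older's inequality, the count~\eqref{eq:crude}, and $\binom J\ell\leq\theta^{-\ell}e^{\theta J}$.
Provided that $C_1\sqrt\eta\leq1$, we obtain
\begin{align*}
  \sum_{\gamma\in\Gamma}\PP(Z\in E_\gamma)
  &\leq e^{C_1\ell/\theta}\,|\Gamma|^\theta\Big(\sum_{\gamma\in\Gamma}\pi_\gamma\Big)^{1-\theta} \\
  &\leq\Big[e^{C_1/\theta}\theta^{-2}(C_1\sqrt\eta)^{1/2}\Big]^\ell e^{5\theta D(L+m)}\,2^{-\nu m/4}.
\end{align*}
Put $\kappa=(\nu\log2)/8$.
First choose $\theta$ so that $5\theta D\leq\kappa$.
Then choose $\eta=2^{-\nu p}$, with an integer $p$ so large that the square bracket is at most $1/2$.
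The right-hand side is now at most $2^{-\ell}e^{\kappa(L-m)}$.
Summing over $\ell$ shows that the value $m(Z)$ of $m$ for the path $Z$ satisfies
\begin{equation} \label{eq:mtail}
  \PP(m(Z)=m)\leq e^{\kappa(L-m)} \quad\text{for every } m\geq1 .
\end{equation}
Finally, for $k\geq p$ the set $\{\Delta\leq r_k^\nu\}$ equals $S_{k-p}$, so that $N_k\leq2^{pd}a_{k-p}$ by~\eqref{eq:cover}.
For $k<p$ we have $N_k\leq2^{pd}$.
Hence $M_L\leq2^{pd}(p+L+1+m(Z))$ by~\eqref{eq:alive}, and the theorem follows from~\eqref{eq:mtail}.
\end{proof}

\subsection{Variance Bounds}

The points of GP-UCB are far from quasi-uniform, so their conditional variances cannot be usefully bounded in terms of a fill-distance.
We bound them collectively by reordering a determinant.

\begin{proposition} \label{prop:det}
In the setting of~\eqref{eq:info}, let $Q_i$ be a dyadic cube of side $\rho_i$ that contains $z_i$.
Let $\mathcal T$ be the set of dyadic cubes that contain at least one $Q_i$.
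There is a constant $C_0$ such that
\begin{equation*}
  \sum_{i=1}^n\log\Big(1+\frac{V_i}{v_i}\Big)\leq C_0|\mathcal T|+\sum_{i=1}^n\log\Big(1+\frac{C_0\rho_i^{2\nu}}{v_i}\Big).
\end{equation*}
\end{proposition}
\begin{proof}
Let $q=\lfloor\nu\rfloor+1$ and fix a tensor grid of $q^d$ points in $\Omega$.
For a dyadic cube $Q$ of side $r$, let $X_Q$ be the scaled copy of this grid in $Q$ and let $(u_z)_{z\in X_Q}$ be its tensor product Lagrange polynomials.
These are bounded on $Q$ by a constant and reproduce polynomials of total degree less than $q$.
By Taylor's theorem,
\begin{equation*}
  \Big|e^{\mathrm i\xi\cdot x}-\sum_{z\in X_Q}u_z(x)e^{\mathrm i\xi\cdot z}\Big|\lesssim\min\{1,r\norm{\xi}\}^q \quad\text{for } x\in Q.
\end{equation*}
Since $q>\nu$, it follows from~\eqref{eq:var} that $\Var[Z(x)-\sum_zu_z(x)Z(z)]\lesssim r^{2\nu}$.
Suppose that $Z$ is observed on $X_Q$ with noise variance $r^{2\nu}$, and call these the observations of $Q$.
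Applying the same weights to them shows that
\begin{equation} \label{eq:local}
  \Var[Z(x)\mid\text{observations of }Q]\lesssim r^{2\nu} \quad\text{for } x\in Q .
\end{equation}

Add the observations of all $Q\in\mathcal T$ to the list in~\eqref{eq:info} and move them to the front, larger cubes first.
By Lemma~\ref{lem:order}, this does not decrease $\mathcal I$.
Each of the $q^d|\mathcal T|$ new terms is bounded by a constant.
For $Q=\Omega$ this holds because $K$ is bounded, and otherwise it follows from~\eqref{eq:local} for the parent of $Q$.
The term of $(z_i,v_i)$ is bounded as claimed by~\eqref{eq:local} for $Q_i$.
\end{proof}

We apply the proposition to the second half of a run of GP-UCB with a non-decreasing sequence $(\beta_t)$.
Fix $n\geq2$ with $\beta_n\geq1$, an integer $L\geq1$, and a number $A\geq1$ with $A^2\geq\max_xK(x,x)$.
Set
\begin{equation*}
  I=\{t:n/2<t\leq n\}, \qquad s_t=\sigma_{t-1}(x_t), \qquad \varepsilon=r_L^\nu .
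\end{equation*}
For $t\in I$, let $k_t$ be the largest $k\in\{0,\ldots,L\}$ such that $s_t\leq Ar_k^\nu$, and let $Q_t$ be a dyadic cube of side $\rho_t=r_{k_t}$ that contains $x_t$.
Then
\begin{equation} \label{eq:rho}
  \rho_t^\nu<2^\nu s_t/A \ \text{ if } k_t<L \qquad\text{and}\qquad \rho_t^\nu=\varepsilon \ \text{ if } k_t=L .
\end{equation}
Let $\mathcal T$ be the set of dyadic cubes that contain some $Q_t$.
Conditional variances increase when observations are dropped or made noisier.
Hence Proposition~\ref{prop:det}, applied to the realised points $(x_t)_{t\in I}$, gives
\begin{equation} \label{eq:det}
  \sum_{t\in I}\log\Big(1+\frac{s_t^2}{v_t}\Big)\leq C_0|\mathcal T|+\sum_{t\in I}\log\Big(1+\frac{C_0\rho_t^{2\nu}}{v_t}\Big)
\end{equation}
for any positive numbers $v_t\geq\tau^2$.

\begin{lemma} \label{lem:tree}
Outside an event of probability at most $\varepsilon+Cn\varepsilon^{-C}\exp(-\beta_{\lceil n/2\rceil}^2/2)$,
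\begin{equation} \label{eq:tree}
  \Delta(x_t)\leq2\beta_ns_t+\varepsilon \ \text{ for all } t\in I \qquad\text{and}\qquad |\mathcal T|\leq C(A\beta_n)^{d/\nu}M_L .
\end{equation}
\end{lemma}
\begin{proof}
The first inequality follows from Lemma~\ref{lem:ucb} and~\eqref{eq:grid}.
We show that it implies the second.
A cube in $\mathcal T$ of side $r_k$ contains some $x_t$ with $k\leq k_t\leq L$, and then $\Delta(x_t)\leq3A\beta_nr_k^\nu$.
Let $p$ be the least integer with $2^{\nu p}\geq3A\beta_n$.
If $k\geq p$, the cube meets $\{\Delta\leq r_{k-p}^\nu\}$, so $\mathcal T$ has at most $C2^{pd}N_{k-p}$ cubes of side $r_k$.
The number of dyadic cubes with $k<p$ is at most $2^{pd}$.
Summing over $k$ completes the proof.
\end{proof}

\subsection{Main Result for Exact Evaluations}

\begin{theorem} \label{thm:main}
Suppose that Assumption~\ref{ass} holds and that the evaluations are exact.
Let $\alpha=2\nu/(2\nu+d)$.
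\begin{enumerate}
\item Let $b>0$ and run~\eqref{eq:ucb} with $\beta_t=bt^{\alpha/2}$.
Let $\hat x_n$ be a point among $x_1,\ldots,x_n$ with the largest observed value.
There is $c>0$, depending also on $b$, such that $\E[\Delta(\hat x_n)]\leq\exp(-cn^\alpha)$ for all large $n$.
\item There is $C$ such that, for all $n\geq1$, every method that uses at most $n$ evaluations satisfies $\E[\Delta(\hat x)]\geq\exp(-Cn^\alpha)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with the upper bound.
Fix $A$ so large that $\log(1+4^{-\nu}A^2)\geq1+\log(1+C_0)$, and let $L=\lfloor c_1n^\alpha\rfloor$ for a small $c_1>0$.
Let $E$ be the event that~\eqref{eq:tree} holds and $M_L\leq CL$.
We have $\beta_{\lceil n/2\rceil}^2\geq b^2n^\alpha/2$.
If $c_1$ is small enough in terms of $b$, then Lemma~\ref{lem:tree} and Theorem~\ref{thm:near} with $u=L$ give $\PP(E^c)\leq e^{-cL}$ for large $n$.

Suppose that $E$ occurs and that $k_t<L$ for every $t\in I$.
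Take $v_t=\rho_t^{2\nu}$ in~\eqref{eq:det}.
By~\eqref{eq:rho} and the choice of $A$, each term on the left exceeds the corresponding term on the right by at least one.
Because $\beta_n^{d/\nu}=b^{d/\nu}n^{1-\alpha}$, we obtain
\begin{equation*}
  n/2\leq|I|\leq C_0|\mathcal T|\leq C\beta_n^{d/\nu}L\leq Cb^{d/\nu}c_1n .
\end{equation*}
This is false if $c_1$ is small enough.
On $E$ there is therefore some $t\in I$ with $k_t=L$.
For this $t$ we have $s_t\leq A\varepsilon$, and so $\Delta(\hat x_n)\leq\Delta(x_t)\leq3A\beta_n\varepsilon$.
By the Cauchy--Schwarz inequality,
\begin{equation*}
  \E[\Delta(\hat x_n)]\leq3A\beta_n2^{-\nu L}+2\,\E\big[\max\nolimits_\Omega Z^2\big]^{1/2}\,\PP(E^c)^{1/2},
\end{equation*}
which proves the first claim.

For the lower bound, let $k$ be the least integer with $2^{kd}>n+1$ and let $a\in(0,1]$.
Let $\mathcal B$ consist of the functions $3ar_k^{-\nu}\phi_{k,z}$, where $z$ runs over the centres of the dyadic cubes of side $r_k$.
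These bumps have height $3a$ and disjoint supports.
Also $|\mathcal B|\lesssim n$, and their squared norms are at most $Ca^2n^{2\nu/d}$ by Lemma~\ref{lem:bumps}.
At least one of them vanishes at $\hat x$ and at all evaluation points.
The event $F$ of Proposition~\ref{prop:hidden}, with $\varepsilon=a$, thus contains $\{\max_\Omega|Z|<a\}$.
That proposition and~\eqref{eq:smallball} yield
\begin{equation*}
  \E[\Delta(\hat x)]\geq a\,\PP(\Delta(\hat x)>a)\gtrsim an^{-2}\exp\big(\!-Ca^{-d/\nu}-Ca^2n^{2\nu/d}\big).
\end{equation*}
For $a=n^{-\alpha\nu/d}$ both $a^{-d/\nu}$ and $a^2n^{2\nu/d}$ equal $n^\alpha$, and the second claim follows.
\end{proof}

\subsection{Adaptive Stopping}

By Theorem~\ref{thm:main} and Markov's inequality, a fixed budget of order $\log^{1+d/(2\nu)}(1/\varepsilon)$ suffices to ensure that $\PP(\Delta(\hat x)>\varepsilon)\leq\varepsilon$.
We now show that, for $\nu<2$, no stopping rule needs less on average.
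The reason is that a typical path is flat enough near its maximiser to hide a bump at most scales.
Let $\Omega_0=[1/4,3/4]^d$.

\begin{lemma} \label{lem:flat}
If $\nu<2$ and $L\geq2$, then
\begin{equation*}
  \E\bigg[\sup_{x\in\Omega_0}\sum_{k=2}^Lr_k^{-\nu}\sup_{|y|\leq r_k}|Z(x+y)+Z(x-y)-2Z(x)|\bigg]\lesssim L .
\end{equation*}
\end{lemma}
\begin{proof}
The random variable is the supremum of the Gaussian process
\begin{equation*}
  X=\sum_{k=2}^L\pm\,r_k^{-\nu}\big(Z(x+y_k)+Z(x-y_k)-2Z(x)\big),
\end{equation*}
indexed by $x\in\Omega_0$, the vectors $|y_k|\leq r_k$, and the signs.
Let $u\in(0,1]$ and let $X'$ correspond to an index with the same signs, $|x-x'|\leq ur_L$, and $|y_k-y_k'|\leq ur_k$.
Put $b_k=e^{\mathrm i\xi\cdot x}(2\cos(\xi\cdot y_k)-2)$, define $b_k'$ likewise, and write $\omega_k=r_k\norm{\xi}$.
Fix $0<\chi<\min\{\nu,2-\nu\}$.
Then
\begin{equation*}
  |b_k-b_k'|\lesssim\min\{1,\omega_k^2,u\omega_k\}\leq u^\chi\min\{\omega_k^\chi,\omega_k^{2-\chi}\}.
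\end{equation*}
Since $\chi<\nu<2-\chi$, summing geometric series gives
\begin{equation*}
  \sum_{k=2}^Lr_k^{-\nu}|b_k-b_k'|\lesssim u^\chi\norm{\xi}^\nu\min\{1,(r_L\norm{\xi})^{\chi-\nu}\}.
\end{equation*}
Hence $\Var[X-X']\lesssim u^{2\chi}L$ by~\eqref{eq:var}.
The same computation with $|b_k|\lesssim\min\{1,\omega_k^2\}$ gives $\Var[X]\lesssim L$.
In the canonical metric of $X$, the index set can thus be covered by $(2/u)^{CL}$ balls of radius $Cu^\chi\sqrt L$.
Dudley's entropy bound yields $\E[\sup X]\lesssim L\int_0^1u^{\chi-1}\sqrt{\log(2/u)}\,\mathrm du\lesssim L$.
\end{proof}

\begin{theorem} \label{thm:stopping}
Suppose that Assumption~\ref{ass} holds with $\nu<2$.
There are $c,\varepsilon_0>0$ with the following property.
If $\varepsilon<\varepsilon_0$ and a method stops after a random number $T$ of exact evaluations and satisfies $\PP(\Delta(\hat x)>\varepsilon)\leq\varepsilon$, then
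\begin{equation*}
  \E[T]\geq c\log^{1+d/(2\nu)}(1/\varepsilon).
\end{equation*}
\end{theorem}
\begin{proof}
Let $x^*$ be the first maximiser of $Z$.
Any function uniformly within $1/3$ of a bump of height one supported in $\Omega_0$ has all its maximisers in $\Omega_0$.
By~\eqref{eq:smallball} and Lemma~\ref{lem:shift}, it follows that $p_0=\PP(x^*\in\Omega_0)$ is positive.

Let $L=\lfloor c_1\log(1/\varepsilon)\rfloor$, where $c_1$ is small enough that $r_L^\nu\geq\varepsilon$.
If $x^*\in\Omega_0$ and $|y|\leq1/4$, then
\begin{equation*}
  \Delta(x^*+y)\leq\Delta(x^*+y)+\Delta(x^*-y)=2Z(x^*)-Z(x^*+y)-Z(x^*-y).
\end{equation*}
Lemma~\ref{lem:flat} and Markov's inequality thus give a constant $C_2$ and an event $E$ of probability at least $p_0/2$ on which $x^*\in\Omega_0$ and
\begin{equation} \label{eq:flat}
  \Delta\leq C_2r_k^\nu \ \text{ on } B(x^*,r_k)
\end{equation}
for at least half of the indices $k\in\{2,\ldots,L\}$.

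Put $q=\lfloor(\log_2L)/(2\nu)\rfloor$.
Let $\mathcal B$ consist of the functions $(C_2+2)2^{\nu q}\phi_{k+q,z}$, where $2\leq k\leq L$ and $z$ is the centre of a dyadic cube of side $r_{k+q}$.
Such a function has height $(C_2+2)r_k^\nu$, is supported in the interior of its cube, and has squared norm at most $CL$.
Moreover, $|\mathcal B|\leq e^{CL}$.
These constants do not depend on $c_1$.
If $c_1$ and $\varepsilon_0$ are small enough, Proposition~\ref{prop:hidden} therefore gives $\PP(F)\leq e^{CL}\varepsilon^{1/2}\leq p_0/4$.

Suppose that $E$ occurs, $F$ does not, and the method stops.
Let $k$ satisfy~\eqref{eq:flat} and consider a dyadic cube of side $r_{k+q}$ inside $B(x^*,r_k)$.
Its bump $h$ satisfies $\max_\Omega(Z+h)\geq Z(x^*)+2r_k^\nu>Z(\hat x)+\varepsilon$.
As $F$ does not occur, the interior of the cube contains $\hat x$ or an evaluation point.
The shells $B(x^*,r_k)\setminus B(x^*,r_{k+1})$ are disjoint, and for large $L$ each contains at least $c2^{qd}$ such cubes.
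Hence $T+1\gtrsim L2^{qd}\gtrsim L^{1+d/(2\nu)}$ with probability at least $p_0/4$.
\end{proof}

\begin{corollary} \label{cor:bm}
For standard Brownian motion on $[0,1]$ we have $-\log e_n\asymp\sqrt n$ as $n\to\infty$.
The least expected number of evaluations needed to ensure $\PP(\Delta(\hat x)>\varepsilon)\leq\varepsilon$ is of order $\log^2(1/\varepsilon)$ as $\varepsilon\to0$.
\end{corollary}
\begin{proof}
Let $Z$ be Brownian motion plus an independent standard normal constant.
Its kernel $1+\min\{x,y\}$ satisfies Assumption~\ref{ass} with $d=1$ and $\nu=1/2$, and the two processes have the same gaps.
A method for $Z$ becomes one for Brownian motion if the constant is drawn from the seed.
A method for Brownian motion becomes one for $Z$ after one additional evaluation at the origin.
Now apply Theorems~\ref{thm:main} and~\ref{thm:stopping}.
\end{proof}

\subsection{Noisy Evaluations}

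\begin{theorem} \label{thm:noisy}
Suppose that Assumption~\ref{ass} holds and that $\tau>0$.
There is $b_0$ such that, for every $b\geq b_0$, the points~\eqref{eq:ucb} with $\beta_t=b\sqrt{\log(t+1)}$ satisfy
\begin{equation*}
  \E[R_n]\leq C\sqrt n\,(\log n)^{1+d/(4\nu)} \quad\text{for all } n\geq2,
\end{equation*}
where $C$ depends also on $\tau$ and $b$.
\end{theorem}
\begin{proof}
Let $L=\lceil(\log_2n)/\nu\rceil$, so that $\varepsilon\asymp1/n$.
For $b_0$ large enough, the exceptional event in Lemma~\ref{lem:tree} has probability $O(1/n)$.
By the Cauchy--Schwarz inequality, it contributes $O(\sqrt n)$ to $\E[\sum_{t\in I}\Delta(x_t)]$.

Take $v_t=\tau^2$ in~\eqref{eq:det}.
As $s_t$ is bounded, $s_t^2\leq C\log(1+s_t^2/\tau^2)$.
Using~\eqref{eq:rho} and $\log(1+x)\leq x$, we get
\begin{equation*}
  \sum_{t\in I}s_t^2\leq C|\mathcal T|+\frac C{A^2}\sum_{t\in I}s_t^2+Cn\varepsilon^2,
\end{equation*}
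where $C$ depends on $\tau$ but not on $A$.
Fixing $A$ large gives $\sum_{t\in I}s_t^2\lesssim|\mathcal T|$.
When~\eqref{eq:tree} holds, it follows that
\begin{equation*}
  \sum_{t\in I}\Delta(x_t)\leq2\beta_n\Big(n\sum_{t\in I}s_t^2\Big)^{1/2}+n\varepsilon\lesssim\beta_n^{1+d/(2\nu)}\sqrt{nM_L}.
\end{equation*}
Theorem~\ref{thm:near} gives $\E[M_L]\lesssim\log n$, so the expected regret over $I$ is $O(\sqrt n(\log n)^{1+d/(4\nu)})$.
The proof is completed by summing this bound over $n,\lfloor n/2\rfloor,\lfloor n/4\rfloor,\ldots$ and adding the bounded contribution of $t=1$.
\end{proof}

\section{Discussion} \label{sec:discussion}

\subsection{Average Case and Worst Case}

Over the unit ball of $H(K)$, the optimal error is $n^{-\nu/d}$ and adaptivity does not improve its order \citep{Bull2011}.
The hardest functions there vanish except for one narrow bump.
The proof of Theorem~\ref{thm:main} shows that functions of this kind also decide the average-case problem.
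The prior assigns probability about $\exp(-a^{-d/\nu})$ to being flat at height $a$, and a bump of that height which fits between $n$ points costs a further factor of about $\exp(-a^2n^{2\nu/d})$.
The exponent $2\nu/(2\nu+d)$ balances the two.

\subsection{Limitations}

We have found the order of $\log e_n$ but not its leading constant, and we do not know whether $n^{-2\nu/(2\nu+d)}\log e_n$ converges.
Theorem~\ref{thm:stopping} does not cover $\nu\geq2$.
For $\nu>2$ we expect adaptive stopping to help, because a non-degenerate smooth peak is too steep to hide a bump at fine scales.
For noisy evaluations we have proved only an upper bound, which matches the lower bounds of \citet{Scarlett2018} and \citet{Wang2022} up to logarithms in the cases that they treat.
Finally, we count only function evaluations, take the maximisation in~\eqref{eq:ucb} to be exact, and assume that the kernel is known.
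Whether the optimal rate survives when $\nu$ is estimated from the adaptively collected data is open.

\end{document}
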